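\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\sL}{\mathsf L}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[uniform embeddings without coarse embeddings]
{\bf Uniform embeddings without coarse embeddings between separable superreflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


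\begin{abstract}
For every $\alpha\in(1/2,1)$ we construct separable superreflexive real Banach spaces $X$ and $Y$ with the following properties. There is a uniform embedding $f:X\to Y$ such that $f$ and $f^{-1}$ are $\alpha$-H\"older at small distances. Yet $X$ does not embed coarsely into $Y$, into a finite power $Y^s$, or into any space finitely representable in such a power. Thus uniform embeddability does not imply coarse embeddability even among separable superreflexive spaces, and the space $\ell_p(Y)$ in Rosendal's embedding theorem cannot be replaced by a finite power of $Y$. As a consequence, $Y^{s+1}$ does not embed coarsely into $Y^s$ for any $s$. The construction uses a snowflake curve, a random coloured hypergraph and complex interpolation.
\end{abstract}

\keywords{Uniform embeddings, coarse embeddings, superreflexive spaces, Cartesian powers}

\subjclass{46B80, 46B85, 46B07}

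\maketitle

\section{introduction}

All Banach spaces are real unless stated otherwise. For a map $f:X\to Y$ between Banach spaces and $t\geq0$, put
\begin{align*}
 \rho_f(t)&=\inf\{\|f(x)-f(x')\|:\ \|x-x'\|\geq t\},\\
 \omega_f(t)&=\sup\{\|f(x)-f(x')\|:\ \|x-x'\|\leq t\}.
\end{align*}
The map $f$ is a \emph{uniform embedding} if $\omega_f(t)\to0$ as $t\downarrow0$ and $\rho_f(t)>0$ for all $t>0$. It is a \emph{coarse embedding} if $\omega_f(t)<\infty$ for all $t$ and $\rho_f(t)\to\infty$ as $t\to\infty$. In both cases, subdividing segments gives $\omega_f(t)\leq C(t+1)$ for some $C$.

\emph{Large distances and small distances.}\quad
An $\varepsilon$-isometry, that is, a map which changes no distance by more than $\varepsilon$, is a very special coarse embedding. Cheng and Zhou \cite{cheng} asked whether it forces the existence of an isometric embedding. Sun and Zhang \cite{sun} recently showed that it does not, even for separable spaces. Their maps are uniform embeddings as well, so they leave untouched the more basic question of whether embeddability at large distances and at small distances are different relations.

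\begin{problem}\label{problem}
\cite[Problem 1.1]{braga}, \cite[Problem 12]{ros2}
Are uniform embeddability and coarse embeddability of one Banach space into another equivalent?
\end{problem}

The answer is positive when the target is a Hilbert space (Randrianarivony \cite{ran}) or $\ell_\infty$ (Kalton \cite{kal1}). On the other hand, Kalton \cite{kal2} found separable spaces which are coarsely equivalent but not uniformly homeomorphic, and Naor \cite{naor} found a Lipschitz map on a net which is at infinite distance from every uniformly continuous map. Both implications in Problem \ref{problem} are listed as open in the recent paper of Das \cite{das}.

\emph{From uniform embeddings to coarse embeddings.}\quad
For one of the two implications, the positive results come close to a full answer. Braga \cite{braga} proved it for minimal targets, and Rosendal proved the following; see \cite[Theorems 2 and 3]{ros1} and \cite[Theorem 3]{ros2}.

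\begin{theorem}[Rosendal]\label{thm:ros}
Suppose that $X$ embeds uniformly into $Y$. Then $X$ embeds coarsely into $\ell_p(Y)$ for every $1\leq p<\infty$. If the uniform embedding has bounded range, then $X$ embeds coarsely into $Y\oplus Y$. If $Y\oplus Y$ is isomorphic to a subspace of $Y$, then $X$ embeds coarsely into $Y$.
\end{theorem}

We prove that this implication nevertheless fails for separable superreflexive spaces, and that no finite number of copies of the target repairs it. We write $Y^s$ for the product of $s$ copies of $Y$ with the maximum norm.

\begin{theorem}\label{thm:main}
For every $\alpha\in(1/2,1)$ there are separable superreflexive Banach spaces $X$ and $Y$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are a map $f:X\to Y$ and $c_\alpha>0$ such that, for all $x,x'\in X$ and $d=\|x-x'\|$,
\begin{equation}\label{eq:main}
 c_\alpha\min\{1,d^{1/\alpha}\}\leq\|f(x)-f(x')\|\leq\max\{d,d^\alpha\}.
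\end{equation}
In particular, $X$ embeds uniformly into $Y$.
\item For every $s\geq1$, there is no coarse embedding of $X$ into $Y^s$, nor into any Banach space finitely representable in $Y^s$.
\end{enumerate}
The space $X$ has an unconditional basis, and $Y$ has an unconditional finite-dimensional decomposition.
\end{theorem}

Figiel \cite{figiel} constructed a reflexive space which is not isomorphic to its square. Theorem \ref{thm:main} gives a nonlinear counterpart.

\begin{corollary}\label{cor:square}
There is an infinite-dimensional separable superreflexive space $Y$ such that, for every $s\geq1$, $Y^{s+1}$ does not embed coarsely into $Y^s$.
\end{corollary}

The spaces $X$ and $Y$ are sums of finite-dimensional blocks, and $f$ applies a snowflake curve to each coordinate. The norms of a block are governed by a large random family of sets of coordinates, called lines. We show that an arbitrary map with $\omega_g(t)\leq t+1$ acts almost coordinatewise on many lines, in one of finitely many ways. Each line is assigned one of these ways in advance, and the corresponding increment is made short in $Y$. This can be done without destroying \eqref{eq:main}, but it contradicts any prescribed rate at which $\rho_g$ tends to infinity.

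Several ingredients have known sources. Separating the blocks by decreasing exponents goes back to Figiel \cite{figiel}, and the curve is of the kind used by Assouad \cite{assouad}. Interpolation with a Hilbert space is used as in Pisier \cite{pisier}. Smoothing a map and applying a cotype estimate to its derivative is in the spirit of Mendel and Naor \cite{mn}.

\section{preliminaries}

We fix $\alpha\in(1/2,1)$ throughout. Euclidean norms and cardinalities are denoted by $|\cdot|$, and $[n]=\{1,\dots,n\}$. Let $E$ be a Euclidean space and $I\subseteq[n]$. For $y\in E^n$, the vector $y\one_I$ agrees with $y$ on $I$ and vanishes elsewhere. For $e\in E$, the vector $e\one_I$ equals $e$ on $I$ and vanishes elsewhere. We write $\one_k$ for $\one_{\{k\}}$.

A Banach lattice $L$ is \emph{$2$-convex} if $\|(\sum|x_i|^2)^{1/2}\|^2\leq\sum\|x_i\|^2$ for all finite families $(x_i)$. It has a \emph{lower $p$-estimate} if $\|\sum x_i\|^p\geq\sum\|x_i\|^p$ for all finite disjoint families, and an \emph{upper $p$-estimate} if the reverse inequality holds. In this paper these three notions always carry the constant one. We use the following classical result.

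\begin{theorem}\cite[Theorems 1.f.7 and 1.f.10]{lt}\label{thm:lattice}
Let $1<p<q<\infty$. A Banach lattice with a lower $p$-estimate is $q$-concave, with a constant depending only on $p$ and $q$:
\[
 \Big(\sum\|x_i\|^q\Big)^{1/q}\leq C(p,q)\Big\|\Big(\sum|x_i|^q\Big)^{1/q}\Big\|.
\]
A $q$-concave Banach lattice with an upper $r$-estimate for some $r>1$ is superreflexive.
\end{theorem}

Let $\xi_1,\xi_2,\dots$ be independent standard Gaussian variables. For a Banach space $Z$ and $q\geq2$, let $\beta_q(Z)$ be the least $\beta\in[0,\infty]$ such that
\begin{equation}\label{eq:bessel}
 \Big(\sum_{k=1}^n\|\E\,\xi_k\varphi\|^q\Big)^{1/q}\leq\beta\,(\E\|\varphi\|^2)^{1/2}
\end{equation}
for all $n$ and all square integrable $Z$-valued random variables $\varphi$. This constant is nonincreasing in $q$. It does not increase on passing to subspaces, or to quotients (lift simple functions), and $\beta_q(Z_1\oplus_1Z_2)\leq\beta_q(Z_1)+\beta_q(Z_2)$. Bessel's inequality and John's theorem give $\beta_q(Z)\leq\sqrt{\dim Z}$.

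\begin{lemma}\label{lem:beta}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $L$ be a $2$-convex Banach lattice of sequences with a lower $p$-estimate, $p\geq2$, and let $E_j$ be Euclidean spaces. The space $U$ of sequences $y_j\in E_j$ with norm $\|(|y_j|)_j\|_L$ is superreflexive, and $\beta_q(U)\leq C(p,q)$ for $q>p$.
\item Let $V$ be an $\ell_2$-sum of finite-dimensional complex interpolation spaces $[V^0,V^1]_{1-\alpha}$, in each of which $V^0$ is a Hilbert space. Then $V$ is uniformly convex and $\beta_{2/\alpha}(V)\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $z_k=\E\,\xi_k\varphi$. Bessel's inequality in $E_j$ gives $\sum_k|z_k(j)|^2\leq\E|\varphi_j|^2$. By $q$-concavity and $2$-convexity,
\[
 \Big(\sum_k\|z_k\|^q\Big)^{1/q}\leq C(p,q)\big\|\big((\E|\varphi_j|^2)^{1/2}\big)_j\big\|_L
 \leq C(p,q)(\E\|\varphi\|^2)^{1/2}.
\]
In orthonormal coordinates $U$ is itself a $2$-convex and $q$-concave lattice, so it is superreflexive.

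(b) Let $\xi_1,\dots,\xi_n$ be any real orthonormal system on a probability space. The operator $\varphi\mapsto(\E\,\xi_k\varphi)_k$ is a contraction from $L_2(V^0)$ to $\ell_2^n(V^0)$, and from $L_2(V^1)$ to $\ell_\infty^n(V^1)$. Interpolation \cite[Chapters 4 and 5]{bl} gives \eqref{eq:bessel} in each summand, with $q=2/\alpha$ and $\beta=1$. By Minkowski's inequality it holds in $V$. For the system consisting of the constant $1$ and a random sign, it reads
\[
 \Big\|\frac{x+y}2\Big\|^q+\Big\|\frac{x-y}2\Big\|^q\leq\Big(\frac{\|x\|^2+\|y\|^2}2\Big)^{q/2},
\]
which gives uniform convexity.
\end{proof}

\section{The counterexample}

\subsection{A curve and a family of lines}

We need a curve whose chords, in a prescribed range, cannot have nearby directions unless they have comparable lengths.

\begin{lemma}\label{lem:curve}
There are $C_1,\Lambda\geq1$, depending only on $\alpha$, with the following property. For all $\sigma,T>0$ there are a finite-dimensional Euclidean space $E$, a curve $\gamma:\R\to E$ with $\gamma(0)=0$, an even convex function $\Phi:\R\to[0,\infty)$, and a subset $D_*$ of the set of chords $D=\{\gamma(t)-\gamma(t'):t,t'\in\R\}$ such that:
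\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Phi(d)\leq d^2$, $\Phi(\sigma)=\sigma^2/2$, and $\lambda^{2\alpha}\Phi(d)\leq\Phi(\lambda d)\leq\lambda^2\Phi(d)$ for $\lambda\geq1$;
\item $C_1^{-1}\Phi(t-t')^{1/2}\leq|\gamma(t)-\gamma(t')|\leq C_1\Phi(t-t')^{1/2}$;
\item if $z,z'\in D_*$ and $\langle z,z'\rangle\geq|z||z'|/2$, then $|z'|\leq\Lambda|z|$;
\item every $z\in D\setminus D_*$ satisfies $|z|\leq C_1\sigma$ or $|z|\geq T$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the rescaling $\sigma\gamma(t/\sigma)$, $\sigma^2\Phi(d/\sigma)$, it suffices to treat $\sigma=1$. For an integer $m\geq1$ put
\[
 \gamma(t)=\Big(\big(2^{j\alpha}(\exp(\mathrm i2^{-j}t)-1)\big)_{j=0}^m,\ 2^{m(\alpha-1)}t\Big)\in\mathbb C^{m+1}\oplus_2\R.
\]
Let $\psi(d)$ equal $d$ on $[0,1]$, $d^\alpha$ on $[1,2^m]$, and $2^{m(\alpha-1)}d$ on $[2^m,\infty)$. Put $\Phi(d)=\int_0^{|d|}\psi(t)^2\,dt/t$. The function $\psi(t)/t^\alpha$ is nondecreasing and $\psi(t)/t$ is nonincreasing. Hence $\Phi$ is convex, (a) holds, and $\psi^2/2\leq\Phi\leq\psi^2$ on $[0,\infty)$.

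Below, $C$ depends only on $\alpha$. Let $z=\gamma(t)-\gamma(t')$ and $d=|t-t'|$. Then $|z_j|\leq2^{j\alpha}\min\{2,2^{-j}d\}$ for $0\leq j\leq m$, and in particular $|z|\leq Cd$. For $1\leq h\leq2^m$, the part of $z$ on the coordinates with $2^j\leq h$ has norm at most $Ch^\alpha$. The remaining part, including the last coordinate, has norm at most $Cdh^{\alpha-1}$. Taking $h=\min\{d,2^m\}$ when $d\geq1$, we obtain $|z|\leq C\psi(d)$ for all $d$. The reverse estimate follows from the last coordinate if $d\geq2^m$, and otherwise from the least $j\geq0$ with $2^j\geq d$. This proves (b).

Let $D_*$ consist of the chords with $1\leq d\leq2^m$. Then (d) holds when $m$ is large. If $z,z'\in D_*$ correspond to $d\leq d'$, splitting the coordinates at $h=\sqrt{dd'}$ gives
\[
 |\langle z,z'\rangle|\leq Ch^\alpha|z|+Cdh^{\alpha-1}|z'|
 \leq C(d/d')^{(1-\alpha)/2}|z||z'|.
\]
Under the hypothesis of (c) this bounds $d'/d$, and (c) follows from (b).
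\end{proof}

Put
\[
 \kappa=(1-\alpha)/4,\qquad \ell=\lceil4/\kappa\rceil.
\]
When $a$ divides $n$, let $\cP$ be the partition of $[n]$ into intervals of length $a$.

\begin{lemma}\label{lem:lines}
Let $a>6$ be an integer and $\Omega$ a nonempty finite set. There is $\eta>0$ such that, for every sufficiently large multiple $n$ of $a$, there is a family $\cA$ of $n^3$ subsets of $[n]$ of size $a$, called lines, with colours $e_A\in\Omega$, satisfying the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A line has at most six points in common with any other line and with any member of $\cP$.
\item Two distinct points lie in at most $2a^2n$ common lines. Hence each point lies in at most $2a^2n^2$ lines.
\item Let $e\in\Omega$ and $\Gamma\subseteq[n]$ with $|\Gamma|\geq n/(2|\Omega|)$. Let $T_k\subseteq[n]\setminus\{k\}$, $k\in\Gamma$, be sets such that each point belongs to $T_k$ for at most $n^{1-\kappa}$ indices $k$. Then there are at least $\eta n^3$ lines $A\subseteq\Gamma$ of colour $e$ such that
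\[
 |\{k\in A:\ T_k\cap B\neq\emptyset\}|\leq\ell,\qquad\forall\;B\in\cA\cup\cP.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $n^3$ lines and their colours uniformly and independently. A random line meets a fixed set of size $a$ in at least seven points with probability $O(n^{-7})$, so (a) fails with probability $O(1/n)$. The expected number of lines through two given points is at most $a^2n$. By Chernoff's bound, (b) fails with probability $o(1)$.

Fix $e$, $\Gamma$ and $(T_k)$ as in (c), and put $3\eta=(4|\Omega|)^{-a}/|\Omega|$. For large $n$, a line has colour $e$ and lies in $\Gamma$ with probability at least $3\eta$. By Hoeffding's inequality, there are at least $2\eta n^3$ such lines, except with probability at most $\exp(-2\eta^2n^3)$.

Say that $B$ \emph{spoils} $A$ if $T_k\cap B\neq\emptyset$ for more than $\ell$ indices $k\in A\cap\Gamma$. A fixed set $B$ of size $a$ meets $T_k$ for at most $an^{1-\kappa}$ indices, so it spoils a random line with probability $O(n^{-\kappa\ell})=O(n^{-4})$. A line which spoils itself contains distinct points $k,j$ with $j\in T_k$, and this has probability $O(n^{-\kappa})$. These bounds are uniform in $\Gamma$ and $(T_k)$.

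Suppose that at least $\eta n^3$ lines are spoiled by members of $\cA\cup\cP$, and choose one spoiler for each. After loops are deleted, a directed graph of out-degree at most one is $3$-colourable. Hence there is a set $\mathcal I$ of at least $\eta n^3/3$ indices such that each line indexed by $\mathcal I$ is spoiled by itself, by a member of $\cP$, or by a line not indexed by $\mathcal I$. For fixed $\mathcal I$, condition on the lines not indexed by $\mathcal I$. These events then become independent, and each has probability at most $\pi_n=O(n^{-\kappa})$. Thus the probability that at least $\eta n^3$ lines are spoiled is at most $2^{n^3}\pi_n^{\eta n^3/3}\leq\exp(-n^3)$ for large $n$.

There are at most $|\Omega|2^{n+n^2}$ choices of $e$, $\Gamma$ and $(T_k)$. Therefore (c) also fails with probability $o(1)$.
\end{proof}

\subsection{The finite-dimensional blocks}

A \emph{datum} consists of an integer $s\geq1$ and integers $1\leq r_0<r_1<\dots<r_J$, where $J=9^s$. Fix a datum and an exponent $p\in(2/\alpha,4)$. Write $r=r_J$ and, for $0\leq i\leq J$, put
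\begin{equation}\label{eq:H}
 R_i=10\sqrt s\,r_i,\qquad H_0=1,\qquad H_{i+1}=(2\Lambda R_i)^{1/(1-\alpha)}.
\end{equation}
It is essential that $H_i$ depends neither on $p$ nor on $r_i,\dots,r_J$. Put also
\[
 M=R_J,\quad M_1=M^{1/(1-\alpha)},\quad
 \sigma_0=C_1^{-1}M_1^{-\alpha},\quad K=40\sqrt s\,Mr^2/\sigma_0.
\]
Next choose a multiple $a>6$ of $r^2$ so large that, with $\zeta=K\sqrt{6/a}$,
\begin{equation}\label{eq:a}
 \zeta M_1^3\leq1,\qquad \zeta^{p-2}M^p\leq1,\qquad \ell Ka^{1/p-1/2}\leq1.
\end{equation}
Let $a_i=ar_i^2/r^2$. Take $E,\gamma,\Phi,D,D_*$ from Lemma \ref{lem:curve}, with $\sigma=\sigma_0/\sqrt a$ and $T=2M$. Give $E^s$ its Euclidean norm, and let $\Omega$ be a finite $a^{-1/2}$-net in its ball of radius $K/\sqrt a$. Finally, take $n$ and $\cA$ as in Lemma \ref{lem:lines}. The integer $n$ is chosen last and may be arbitrarily large. For a line $A$, let $I_i(A)$ consist of its first $a_i$ points.

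We regard a colour $e=(e^1,\dots,e^s)$ as the linear map $e(c)=\sum_\nu c_\nu e^\nu$ from $\R^s$ to $E$. Call it \emph{tame} if $|e^\nu|\leq10r/\sqrt a$ for all $\nu$. In that case
\begin{equation}\label{eq:tame}
 \sqrt{a_i}\,|e(c)|\leq R_i|c|,\qquad\forall\;c\in\R^s,\ 0\leq i\leq J.
\end{equation}
The next lemma selects the vectors which can safely be made short.

\begin{lemma}\label{lem:label}
For every tame colour $e$ there is $i=i(e)\in\{0,\dots,J\}$ with the following property. If $I\subseteq[n]$, $|I|=a_i$ and $v(c)=H_i^{-1}e(c)\one_I$, then
\begin{equation}\label{eq:safe}
 |v(c)|\leq10|v(c)-z|+|c|^\alpha,\qquad\forall\;|c|\leq1,\ z\in D^n.
\end{equation}
\end{lemma}

\begin{proof}
Call $y\in E$ \emph{resonant} if $\dist(y,D_*)<|y|/10$. The direction of a resonant vector is within $1/5$ of the direction of a corresponding chord. By the usual volume estimate, the unit sphere of the range of $e$ can be partitioned into at most $J=9^s$ cells of diameter at most $1/2$. If two resonant vectors $y,y'$ have directions in the same cell, then the directions of the corresponding chords are less than $1$ apart. Lemma \ref{lem:curve}(c) then gives $|y|\leq2\Lambda|y'|$.

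For a cell $P$, let $t_P\in[0,\infty]$ be the infimum of $|c|$ over those $c$ for which $e(c)$ is resonant with direction in $P$. The $J+1$ intervals $(1/H_{i+1},1/H_i]$ are disjoint. Choose $i$ so that the corresponding interval contains no $t_P$.

Let $|c|\leq1$ and $y=e(c/H_i)$. We may assume that $|v(c)|=\sqrt{a_i}\,|y|>|c|^\alpha$. Suppose that $y$ is resonant, with direction in $P$. Then $t_P\leq|c|/H_i\leq1/H_i$. The preceding comparison and \eqref{eq:tame} give
\[
 t_P^\alpha\leq|c|^\alpha<\sqrt{a_i}\,|y|\leq2\Lambda R_it_P.
\]
Thus $t_P>1/H_{i+1}$, contrary to the choice of $i$.

So $y$ is not resonant. Since $|y|\leq M$, Lemma \ref{lem:curve}(d) shows that $|y|\leq10|y-z_k|+C_1\sigma$ for every chord $z_k\in D$. Taking the Euclidean norm over $k\in I$, we get
\[
 |v(c)|\leq10|v(c)-z|+C_1\sigma\sqrt a=10|v(c)-z|+M_1^{-\alpha}.
\]
Finally, $M|c|\geq|v(c)|>|c|^\alpha$ implies $|c|>1/M_1$, and \eqref{eq:safe} follows.
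\end{proof}

For each line $A$ define a linear map $v_A:\R^s\to E^n$ by
\[
 v_A(c)=H_i^{-1}e_A(c)\one_{I_i(A)},\qquad i=i(e_A),
\]
if $e_A$ is tame, and by $v_A=0$ otherwise. Every $v_A$ satisfies \eqref{eq:safe} and $|v_A(c)|\leq M|c|$. Since $a_i\geq a/r^2\geq a/K^2$, we also have
\begin{equation}\label{eq:flat}
 |v_A(c)\one_B|\leq\zeta\,\big(|A\cap B|/6\big)^{1/2}\,|v_A(c)|,\qquad\forall\;B\subseteq[n].
\end{equation}

\emph{The spaces $\sL$, $\sU$ and $\sX$.}\quad
Call a set \emph{admissible} if it is contained in a member of $\cA\cup\cP$. Let $\sL$ be $\R^n$ with the norm
\[
 \|x\|_\sL=\max_{\mathcal B}\Big(\sum_{B\in\mathcal B}|x\one_B|^p\Big)^{1/p},
\]
where $\mathcal B$ ranges over the families of pairwise disjoint admissible sets. This lattice is $2$-convex by Minkowski's inequality. It has a lower $p$-estimate because subsets of admissible sets are admissible. Let $\sU$ be $E^n$ with the norm given by the same formula. Then $\|y\|_\sU=|y|$ when $y$ is supported in a line. In general, H\"older's inequality and the partition $\cP$ give
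\begin{equation}\label{eq:U}
 \begin{gathered}
 \max_k|y_k|\leq\|y\|_\sU\leq|y|\leq(n/a)^{1/2-1/p}\|y\|_\sU,\\
 \|x\|_\sL\leq a^{1/2-1/p}\|x\|_p.
 \end{gathered}
\end{equation}
The function $\mu(x)=\|(\Phi(x_k)^{1/2})_k\|_\sL^2$ is convex, since $\Phi$ is convex and $\sL$ is $2$-convex. Let $\sX$ be $\R^n$ with unit ball $\{\mu\leq1\}$. As $\Phi(d)\leq d^2$, we have $\|x\|_\sX\leq\|x\|_\sL$.

Define $b>0$ by $a_0\Phi(b/r_0)=1$. By Lemma \ref{lem:curve}(a), $a_i\Phi(b/r_i)\geq1$, and $\Phi(d)\geq\sigma d/2$ for $d\geq\sigma$. Consequently, for every line $A$,
\begin{equation}\label{eq:b}
 \|b\one_{I_0(A)}\|_\sX=r_0,\qquad\|b\one_{I_i(A)}\|_\sX\geq r_i,\qquad
 b\leq\frac{2r^2}{\sigma_0\sqrt a}.
\end{equation}

\emph{The spaces $\sV$ and $\sY$.}\quad
Take a singular value decomposition of each $v_A$. Let $(\lambda_\iota,o_\iota,u_\iota)_\iota$ list, over all lines $A$, the singular values $\lambda_\iota>1$ together with their unit singular vectors, so that $v_A(o_\iota)=\lambda_\iota u_\iota$. Then $\lambda_\iota\leq M$. Vectors $u_\iota$ belonging to the same line are orthogonal. Hence, by \eqref{eq:flat} and Lemma \ref{lem:lines}(a),
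\begin{equation}\label{eq:gram}
 |\langle u_\iota,u_{\iota'}\rangle|\leq\zeta^2,\qquad\iota\neq\iota'.
\end{equation}
Let $V^0$ be the complexification of the Euclidean space $E^n$. Let $V^1$ be the same vector space, with unit ball the absolutely convex hull of the Euclidean ball and the vectors $\lambda_\iota^{1/(1-\alpha)}u_\iota$. Let $\sV$ be $E^n$ with the norm inherited from $[V^0,V^1]_{1-\alpha}$. By interpolation,
\[
 \|w\|_{V^1}\leq\|w\|_\sV\leq|w|\leq M\|w\|_\sV,\qquad\|u_\iota\|_\sV\leq1/\lambda_\iota.
\]
Finally, let $\sY$ be $E^n$ with the norm
\[
 \|y\|_\sY=\inf\{\|y'\|_\sU+\|w\|_\sV:\ y=y'+w\}.
\]
The preceding inequalities yield
\begin{equation}\label{eq:Y}
 \|y\|_\sY\leq\|y\|_\sU\leq M\|y\|_\sY,\qquad\|v_A(c)\|_\sY\leq\sqrt s\,|c|.
\end{equation}
Moreover,
\begin{equation}\label{eq:wild}
 \|y\|_\sY=|y|\quad\text{if $y$ is supported in a line $A$ with $v_A=0$}.
\end{equation}
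Indeed, a Euclidean unit vector $u$ supported in such a line defines a functional of norm at most one on $\sU$. By \eqref{eq:flat}, $\lambda_\iota^{1/(1-\alpha)}|\langle u,u_\iota\rangle|\leq M_1\zeta\leq1$ for all $\iota$. So this functional also has norm at most one on $V^1$, and therefore on $\sV$ and on $\sY$.

\subsection{The lower estimate for chords}

\begin{lemma}\label{lem:structure}
If $\|w\|_\sV\leq\delta$, then there are a set $S$ of at most $M_1^2$ lines and vectors $c_A\in\R^s$, $A\in S$, such that
\[
 \Big(\sum_{A\in S}|c_A|^2\Big)^{1/2}\leq5\delta,\qquad
 \Big|w-\sum_{A\in S}v_A(c_A)\Big|\leq3\delta.
\]
\end{lemma}

\begin{proof}
We may take $\delta=1$. Since $\|w\|_{V^1}\leq1$, taking real parts gives a real decomposition
\[
 w=w_0+\sum_\iota t_\iota u_\iota,\qquad|w_0|\leq1,\qquad\sum_\iota|t_\iota|\leq M_1.
\]
The set $\mathcal W=\{\iota:|t_\iota|>1/M_1\}$ has at most $M_1^2$ elements. By \eqref{eq:gram} and \eqref{eq:a},
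\[
 \Big|\sum_{\iota\notin\mathcal W}t_\iota u_\iota\Big|^2\leq1+\zeta^2M_1^2\leq2.
\]
Thus $|w-\sum_{\mathcal W}t_\iota u_\iota|\leq3$.

Consider the operator $y\mapsto(\langle y,u_\iota\rangle)_{\iota\in\mathcal W}$. By \eqref{eq:gram}, its norm from $V^0$ to $\ell_2(\mathcal W)$ is at most $(1+\zeta^2M_1^2)^{1/2}\leq\sqrt2$. Now multiply its $\iota$-th coordinate by $\lambda_\iota^{-1/(1-\alpha)}$. The resulting operator has norm at most $2$ from $V^1$ to $\ell_2(\mathcal W)$, because it sends each additional generator of the ball to a vector of norm at most $1+\zeta^2M_1^2$. Interpolation of weighted $\ell_2$-spaces gives
\[
 \Big(\sum_{\iota\in\mathcal W}\lambda_\iota^{-2}|\langle w,u_\iota\rangle|^2\Big)^{1/2}\leq2.
\]
Since $|t_\iota|\leq|\langle w,u_\iota\rangle|+|\langle w_0,u_\iota\rangle|+\zeta^2M_1$, it follows that
\[
 \Big(\sum_{\iota\in\mathcal W}(t_\iota/\lambda_\iota)^2\Big)^{1/2}\leq2+\sqrt2+1\leq5.
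\]
Let $S$ be the set of lines represented in $\mathcal W$, and let $c_A$ be the sum of $(t_\iota/\lambda_\iota)o_\iota$ over the $\iota\in\mathcal W$ belonging to $A$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $y\in D^n$, $y=y'+w$ and $\|w\|_\sV\leq1/5$, then
\[
 \|y\|_\sU\leq11\|y'\|_\sU+150\|w\|_\sV^\alpha.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:structure} with $\delta=\|w\|_\sV$, and put $w_A=v_A(c_A)$. Note that $|c_A|\leq1$. For $A\in S$, let $A^\circ$ be obtained from $A$ by removing all other lines of $S$. At most $6M_1^2$ points are removed, so \eqref{eq:flat} and \eqref{eq:a} give
\[
 |w_A\one_{A\setminus A^\circ}|\leq\zeta M_1M|c_A|\leq|c_A|/M_1.
\]
The sum of these errors over $S$ is at most $5\delta$. Hence
\[
 y=y''+w^\circ,\qquad w^\circ=\sum_{A\in S}w_A\one_{A^\circ},\qquad
 \|y''\|_\sU\leq\|y'\|_\sU+8\delta.
\]
The vector $z=y\one_{A^\circ}$ belongs to $D^n$, and $|w_A-z|\leq|y''\one_{A^\circ}|+|c_A|$. By \eqref{eq:safe},
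\[
 |w_A|\leq10|y''\one_{A^\circ}|+11|c_A|^\alpha.
\]
The sets $A^\circ$ are disjoint and admissible, and $\alpha p\geq2$. Therefore
\begin{equation}\label{eq:sum}
 \Big(\sum_{A\in S}|w_A|^p\Big)^{1/p}\leq10\|y''\|_\sU+11(5\delta)^\alpha.
\end{equation}

To estimate $\|w^\circ\|_\sU$, take a disjoint family of admissible sets $B$. Those contained in a line of $S$ contribute at most $\sum_A|w_A|^p$ to $\sum_B|w^\circ\one_B|^p$. Any other $B$ meets each line of $S$ in at most six points, so $|w^\circ\one_B|\leq5\delta M\zeta$ by \eqref{eq:flat}. Since $|w^\circ|\leq5\delta M$, these other sets contribute at most $(5\delta M)^p\zeta^{p-2}\leq(5\delta)^p$. Together with \eqref{eq:sum}, this gives
\[
 \|y\|_\sU\leq11\|y''\|_\sU+11(5\delta)^\alpha+5\delta
 \leq11\|y'\|_\sU+150\delta^\alpha.\qedhere
\]
\end{proof}

\subsection{Every map collapses a distant pair}

In the next lemma, $Z$ will play the role of all the other blocks. Put $Q=[-2^{n+1},2^{n+1}]^n$.

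\begin{lemma}\label{lem:collapse}
Let $2\leq q<p$ and $\beta<\infty$. If $n$ is sufficiently large, then the following holds for every Banach space $Z$ with $\beta_q(Z)\leq\beta$. Let $g^1,\dots,g^s:\sX\to\sY\oplus_1Z$ be Borel maps with finite range such that
\[
 \|g^\nu(x)-g^\nu(x')\|\leq\|x-x'\|_\sX+1,\qquad\forall\;x,x'\in\sX,\ \nu\leq s.
\]
Then there are $i\in\{0,\dots,J\}$ and $x,x'\in Q$ such that
\[
 \|x-x'\|_\sX\geq r_i,\qquad\max_\nu\|g^\nu(x)-g^\nu(x')\|\leq\sqrt s\,H_i+8.
\]
\end{lemma}

\begin{proof}
The symbols $O$ and $o$ refer to $n\to\infty$. They may depend on $q$, $\beta$ and the parameters chosen before $n$, but not on $Z$, the maps $g^\nu$, or the point $x$.

\emph{Step 1: smoothing.}
Let $\xi=(\xi_1,\dots,\xi_n)$ and $\tau=(2a^{1/2-1/p}n^{1/p})^{-1}$. By \eqref{eq:U} and $p<4$, we have $\E\|\tau\xi\|_\sX^2\leq1$. Put
\[
 G^\nu(x)=\E\,g^\nu(x+\tau\xi),\qquad\varphi^\nu_x=g^\nu(x+\tau\xi)-g^\nu(x).
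\]
Then $(\E\|\varphi_x^\nu\|^2)^{1/2}\leq2$, so $\|G^\nu(x)-g^\nu(x)\|\leq2$. The map $G^\nu$ is smooth, and
\[
 \partial_kG^\nu(x)=\tau^{-1}\E\,\xi_k\varphi_x^\nu,\qquad
 \partial_k\partial_lG^\nu(x)=\tau^{-2}\E\,\xi_k\xi_l\varphi_x^\nu\quad(k\neq l).
\]
Write $G^\nu=(F^\nu,G_Z^\nu)$, and regard $F=(F^1,\dots,F^s)$ as a map into $(E^s)^n$, with coordinates $F_j(x)\in E^s$. Apply Bessel's inequality to the orthonormal systems $(\xi_k)$ and $(\xi_k\xi_l)_{k<l}$, and use \eqref{eq:U} and \eqref{eq:Y}. At every point we obtain
\begin{gather}
 \sum_k|\partial_kF|^2\leq4sM^2\tau^{-2}(n/a)^{1-2/p}=16sM^2n,\label{eq:d1}\\
 \max_j\sum_k|\partial_kF_j|^2=O(n^{2/p}),\qquad
 \sum_{k\neq l}|\partial_k\partial_lF|^2=O(n^{1+2/p}).\label{eq:d2}
\end{gather}
The hypothesis on $Z$ gives
\begin{equation}\label{eq:dZ}
 \frac1n\sum_k\|\partial_kG_Z^\nu\|\leq2\beta\tau^{-1}n^{-1/q}=O(n^{1/p-1/q})=o(1).
\end{equation}

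\emph{Step 2: choice of a base point.}
Put $\Delta_k(x)=F(x+b\one_k)-F(x)$. For $y,y'\in(E^s)^n$ put $\Theta(y,y')=\max_j|y_j||y'_j|$. This is a seminorm in each variable, and $\Theta(y,y')\leq|y||y'|$. For a line $A$ put
\begin{align*}
 \mathcal E_A(x)=\sum_{I\subseteq A}\Big(&\Big|F(x+b\one_I)-F(x)-\sum_{k\in I}\Delta_k(x)\Big|\\
 &+\sum_\nu\|G_Z^\nu(x+b\one_I)-G_Z^\nu(x)\|\Big).
\end{align*}
We claim that some $x\in[-2^n,2^n]^n$ satisfies
\begin{align}
 \frac1n\sum_k|\Delta_k(x)|^2&\leq68sM^2b^2,\label{eq:x1}\\
 \frac1{n^3}\sum_{A\in\cA}\mathcal E_A(x)&=o(1),\label{eq:x2}\\
 \frac1{n^2}\sum_{k\neq l}\Theta(\Delta_k(x),\Delta_l(x))&=O(n^{-2\kappa}).\label{eq:x3}
\end{align}
Let $x$ be uniformly distributed in this cube. By Markov's inequality, there is a point at which all three left sides are at most four times their means. We estimate these means. Translating $x$ by a vector in $[0,b]^n$ changes the mean of a bounded function $h$ by at most $nb2^{-n}\sup|h|$. The functions of the derivatives used below are $O(n^2)$ by Step 1, so all such translations cost exponentially small errors.

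First, $|\Delta_k(x)|^2\leq b\int_0^b|\partial_kF(x+t\one_k)|^2\,dt$. By \eqref{eq:d1}, the mean of the left side of \eqref{eq:x1} is at most $17sM^2b^2$ for large $n$.

Next, telescoping twice expresses $F(x+b\one_I)-F(x)-\sum_{k\in I}\Delta_k(x)$ as
\[
 \sum_{k,l\in I,\ k<l}\int_0^b\!\!\int_0^b
 \partial_k\partial_lF\big(x+b\one_{I\cap[k-1]}+t\one_k+t'\one_l\big)\,dt\,dt'.
\]
Also $G_Z^\nu(x+b\one_I)-G_Z^\nu(x)=\sum_{k\in I}\int_0^b\partial_kG_Z^\nu(x+t\one_I)\,dt$. By Lemma \ref{lem:lines}(b), an average over the points or pairs of points of a random line is at most a constant times the average over all points or pairs. Thus \eqref{eq:d2} and \eqref{eq:dZ} bound the mean of the left side of \eqref{eq:x2} by $O(n^{1/p-1/2}+n^{1/p-1/q})=o(1)$.

Finally, $\Theta(\Delta_k(x),\Delta_l(x))\leq\int_0^b\int_0^b\Theta(y,y')\,dt\,dt'$, where
\[
 y=\partial_kF(x+t\one_k),\qquad y'=\partial_lF(x+t'\one_l).
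\]
Let $\tilde y,\tilde y'$ be the values of $\partial_kF,\partial_lF$ at the common point $x+t\one_k+t'\one_l$. Then
\[
 \Theta(y,y')\leq\Theta(\tilde y,\tilde y')+|y-\tilde y||y'|+|\tilde y||y'-\tilde y'|.
\]
Average over $x$ and $k\neq l$. The mean squares of $|y-\tilde y|$ and $|y'-\tilde y'|$ are $O(n^{2/p-1})$ by \eqref{eq:d2}, and those of $|y'|$ and $|\tilde y|$ are $O(1)$ by \eqref{eq:d1}. After translation, the mean square of $\Theta(\tilde y,\tilde y')$ is also $O(n^{2/p-1})$, because at every point
\[
 \sum_{k,l}\Theta(\partial_kF,\partial_lF)^2\leq\sum_j\Big(\sum_k|\partial_kF_j|^2\Big)^2=O(n^{1+2/p}).
\]
By Cauchy--Schwarz, the mean of the left side of \eqref{eq:x3} is $O(n^{1/p-1/2})$. Since $1/2-1/p>2\kappa$, the claim follows. Fix such a point $x$, and write $\Delta_k=\Delta_k(x)$, with coordinates $\Delta_{k,j}\in E^s$.

\emph{Step 3: choice of a line.}
Let $\delta=1/\log n$ and
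\[
 T_k=\{j\neq k:\ |\Delta_{k,j}|>\delta\}.
\]
By \eqref{eq:x3}, there are $O(n^{2-2\kappa}\log^2n)$ pairs $k\neq l$ with $T_k\cap T_l\neq\emptyset$. Hence, for all but $o(n)$ indices $k$, the set $T_k$ meets $T_l$ for at most $n^{1-\kappa}$ indices $l$, counting $l=k$. By \eqref{eq:x1} and \eqref{eq:b}, at least $3n/4$ indices satisfy
\begin{equation}\label{eq:column}
 |\Delta_k|\leq20\sqrt s\,Mb\leq K/\sqrt a.
\end{equation}
At least $n/2$ indices have both properties. Among them, we can find a set $\Gamma$ with $|\Gamma|\geq n/(2|\Omega|)$ and a colour $e\in\Omega$ such that $|\Delta_{k,k}-e|\leq a^{-1/2}$ for all $k\in\Gamma$. No point belongs to $T_k$ for more than $n^{1-\kappa}$ indices $k\in\Gamma$.

Lemma \ref{lem:lines}(c) supplies at least $\eta n^3$ lines, and by \eqref{eq:x2} one of them satisfies $\mathcal E_A(x)\leq1$. Fix this line. Thus $A\subseteq\Gamma$, $e_A=e$, and every admissible set meets $T_k$ for at most $\ell$ indices $k\in A$.

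\emph{Step 4: the increments along this line.}
We use the formula defining $\|\cdot\|_\sU$ also on $(E^s)^n$. Let $I\subseteq A$. Split each $\Delta_k$, $k\in I$, into its $k$-th coordinate, its restriction to $T_k$, and a remainder $\Delta'_k$.

The sum of the first parts is within Euclidean distance $1$ of $e\one_I$. For the second parts and an admissible set $B$, at most $\ell$ terms are nonzero on $B$, so
\[
 \Big|\sum_{k\in I}\Delta_k\one_{T_k\cap B}\Big|^p\leq\ell^{p}\sum_{k\in I}|\Delta_k\one_B|^p.
\]
Summing over a disjoint family and using \eqref{eq:column} and \eqref{eq:a}, we get
\[
 \Big\|\sum_{k\in I}\Delta_k\one_{T_k}\Big\|_\sU\leq\ell\Big(\sum_{k\in I}|\Delta_k|^p\Big)^{1/p}
 \leq\ell Ka^{1/p-1/2}\leq1.
\]
All coordinates of $\Delta'_k$ have norm at most $\delta$, so $\|\Delta'_k\|_\sU^p\leq(\sqrt a\,\delta)^{p-2}|\Delta_k|^2=o(1)$. The sum of the remainders therefore has $\sU$-norm at most $1$ for large $n$. Adding these three errors, the error $\mathcal E_A(x)\leq1$, and the two smoothing errors, we conclude that
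\begin{equation}\label{eq:rigid}
 \big\|g^\nu(x+b\one_I)-g^\nu(x)-(e^\nu\one_I,0)\big\|\leq8,\qquad\forall\;I\subseteq A,\ \nu\leq s.
\end{equation}

Suppose that $e$ is not tame. Then $v_A=0$, so \eqref{eq:wild}, \eqref{eq:rigid} and \eqref{eq:b} give
\[
 \sqrt{a_0}\,|e^\nu|=\|e^\nu\one_{I_0(A)}\|_\sY\leq r_0+9\leq10r_0,\qquad\forall\;\nu\leq s.
\]
This says that $e$ is tame, a contradiction. So $e$ is tame. Let $i=i(e)$ and $x'=x+b\one_{I_i(A)}\in Q$. Then $\|x-x'\|_\sX\geq r_i$ by \eqref{eq:b}. The vector $e^\nu\one_{I_i(A)}$ is $H_i$ times the value of $v_A$ at the $\nu$-th unit vector, so its $\sY$-norm is at most $\sqrt s\,H_i$ by \eqref{eq:Y}. Now \eqref{eq:rigid} completes the proof.
\end{proof}

\subsection{Assembling the blocks}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enumerate the countably many data by $N=1,2,\dots$, and choose exponents
\[
 4>p_1>q_1>p_2>q_2>\dots>2/\alpha.
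\]
Inductively, construct $\sL_N,\sU_N,\sV_N,\sX_N,\sY_N$ from the $N$-th datum and the exponent $p_N$. Take $n=n_N$ so large that Lemma \ref{lem:collapse} holds with $q=q_N$ and
\begin{equation}\label{eq:betaN}
 \beta=\Big(\sum_{N'<N}\dim\sY_{N'}\Big)^{1/2}+C(p_{N+1},q_N)+1.
\end{equation}
Let $\gamma_N$, $\mu_N$ and $Q_N$ be the corresponding curve, convex function and cube. Put
\[
 L=\Big(\bigoplus_N\sL_N\Big)_{\ell_{2/\alpha}},\qquad
 U=\Big(\bigoplus_N\sU_N\Big)_{\ell_{2/\alpha}},\qquad
 V=\Big(\bigoplus_N\sV_N\Big)_{\ell_2}.
\]
Both $U$ and $V$ lie in the product of the underlying vector spaces of the blocks. Let
\[
 Y=U+V,\qquad\|y\|_Y=\inf\{\|y'\|_U+\|w\|_V:\ y=y'+w\}.
\]
The spaces $\sY_N$ sit isometrically in $Y$ and form a $1$-unconditional decomposition of it.

By Minkowski's inequality, $L$ is $2$-convex with a lower $p_1$-estimate, and its part on the blocks $N'>N$ has a lower $p_{N+1}$-estimate. By Lemma \ref{lem:beta}, $U$ and $V$ are superreflexive. So is $Y$, which is a quotient of $U\oplus_1V$. The same lemma shows that the part of $Y$ on the blocks $N'>N$ has $\beta_{q_N}\leq C(p_{N+1},q_N)+1$. Hence, for
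\[
 Z_N=\{y\in Y:\ y_N=0\},
\]
the constant $\beta_{q_N}(Z_N)$ is at most the number in \eqref{eq:betaN}.

For $x=(x_N)\in\prod_N\sX_N$ put
\[
 \mu(x)=\Big(\sum_N\mu_N(x_N)^{1/\alpha}\Big)^\alpha.
\]
This function is convex, and $\lambda^{2\alpha}\mu(x)\leq\mu(\lambda x)\leq\lambda^2\mu(x)$ for $\lambda\geq1$. Let $X=\{\mu<\infty\}$, with unit ball $\{\mu\leq1\}$. It is a Banach lattice containing every $\sX_N$ isometrically, and
\begin{equation}\label{eq:mu}
 \min\{\|x\|,\|x\|^\alpha\}\leq\mu(x)^{1/2}\leq\max\{\|x\|,\|x\|^\alpha\}.
\end{equation}
In particular, the tails of a vector tend to zero in norm, so the unit vectors form an unconditional basis. Let $x^1,\dots,x^m$ be disjoint vectors whose sum has norm one. The $2$-convexity and the lower $4$-estimate of $L$, together with \eqref{eq:mu}, give
\[
 \sum_j\|x^j\|^4\leq\sum_j\mu(x^j)^2\leq1\leq\sum_j\mu(x^j)\leq\sum_j\|x^j\|^{2\alpha}.
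\]
Thus $X$ has a lower $4$-estimate and an upper $2\alpha$-estimate. It is superreflexive by Theorem \ref{thm:lattice}.

To prove (i), define $f_0:X\to U\subseteq Y$ by $f_0(x)=(\gamma_N(x_{N,k}))_{N,k}$. Let $y=f_0(x)-f_0(x')$ and $d=\|x-x'\|$. Lemma \ref{lem:curve}(b) and \eqref{eq:mu} give
\[
 C_1^{-1}\min\{1,d\}\leq\|y\|_U\leq C_1\max\{d,d^\alpha\}.
\]
Suppose that $\|y\|_Y<\delta\leq1/5$, and write $y=y'+w$ with $\|y'\|_U+\|w\|_V<\delta$. Apply Lemma \ref{lem:lower} in each block and take the $\ell_{2/\alpha}$-norm. This yields
\[
 \|y\|_U\leq11\|y'\|_U+150\|w\|_V^\alpha\leq161\delta^\alpha.
\]
Consequently,
\[
 \min\big\{1/5,\ (\|y\|_U/161)^{1/\alpha}\big\}\leq\|y\|_Y\leq\|y\|_U,
\]
and $f=f_0/C_1$ satisfies \eqref{eq:main}.

To prove (ii), suppose that $W$ is finitely representable in $Y^s$ and that $g:X\to W$ is a coarse embedding. After multiplying $g$ by a constant, we have $\omega_g(t)\leq(t+1)/8$. In \eqref{eq:H}, $H_0=1$, and $H_i$ is determined by $\alpha$, $s$ and $r_{i-1}$ for $i\geq1$. We can therefore choose $r_0<\dots<r_J$, $J=9^s$, successively so that
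\begin{equation}\label{eq:contra}
 \rho_g(r_i-1)>\sqrt s\,H_i+8,\qquad0\leq i\leq J.
\end{equation}
Let $N$ be the index of this datum.

Truncating coordinates and then rounding to a fine grid gives a Borel map $\pi:\sX_N\to Q_N$ with finite range such that $\|\pi(x)-\pi(x')\|\leq\|x-x'\|+1$ everywhere and $\|\pi(x)-x\|\leq1/2$ on $Q_N$. There is a linear map $T$ from the span of $g(\pi(\sX_N))$ into $Y^s$ with $\|w\|\leq\|Tw\|\leq2\|w\|$. The natural identification of $Y$ with $\sY_N\oplus_1Z_N$ multiplies norms by a factor between $1$ and $2$. Hence the $s$ components of $T\circ g\circ\pi$ satisfy the hypotheses of Lemma \ref{lem:collapse}. For the index $i$ and the points $x,x'\in Q_N$ supplied by that lemma,
\[
 \|\pi(x)-\pi(x')\|\geq r_i-1,\qquad\|g(\pi(x))-g(\pi(x'))\|\leq\sqrt s\,H_i+8.
\]
This contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:square}]
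Take $X$, $Y$ and $f$ as above, so that $f(0)=0$. Suppose that $Y^{s+1}$ embeds coarsely into $W=Y^s$. Iterating, we obtain a coarse embedding $\Psi:W\oplus_\infty W\to W$. We may assume that $\Psi(0,0)=0$ and $\omega_\Psi(t)\leq t/2+1$.

Regard $Y$ as a subspace of $W$. Choose $t_i\geq1$ such that the $i$-th iterate of $\rho_\Psi$ takes a value at least $i$ at $c_\alpha t_i$. Put $f_i(x)=t_if(t_i^{-1/\alpha}x)$. By \eqref{eq:main}, $\omega_{f_i}(t)\leq t+1$ and $\rho_{f_i}(t_i^{1/\alpha})\geq c_\alpha t_i$. Define
\[
 g_m(x)=\Psi\big(f_1(x),\Psi\big(f_2(x),\dots,\Psi(f_m(x),0)\dots\big)\big).
\]
By induction, every nested expression of this form vanishes at $0$ and has expansion modulus at most $t+2$. Moreover, $\rho_{g_m}(t_i^{1/\alpha})\geq i$ for $i\leq m$. Comparing the innermost arguments gives
\[
 \|g_{m'}(x)-g_m(x)\|\leq2^{-m}(\|x\|+2)+2,\qquad m'\geq m.
\]
Choose $m(x)$ with $2^{m(x)}\geq\|x\|+2$, and put $g(x)=g_{m(x)}(x)$. Then $\|g(x)-g_m(x)\|\leq3$ for all $m\geq m(x)$. It follows that $\omega_g(t)\leq t+8$ and $\rho_g(t_i^{1/\alpha})\geq i-6$ for every $i$. Thus $g:X\to Y^s$ is a coarse embedding, contrary to Theorem \ref{thm:main}(ii).
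\end{proof}

\begin{remark}
The restriction $\alpha<1$ in Theorem \ref{thm:main} is necessary. A map satisfying \eqref{eq:main} with $\alpha=1$ is Lipschitz. If $X$ is separable and $Y$ is reflexive, such a map has a point of G\^ateaux differentiability \cite[Theorem 6.42]{benyamini}, and its derivative there is a linear isomorphic embedding of $X$ into $Y$.
\end{remark}

\end{document}
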